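\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}

\title{A Hodge index theorem for surfaces in projective fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_1,\dots,X_r$ be smooth surfaces with nef normal bundles in a smooth projective fourfold.
We prove that $(\sum a_iX_i)^2\geq\frac12(\sum a_i\sqrt{X_i^2})^2$ for all $a_i\geq0$; the constant is optimal.
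When one normal bundle is globally generated, we bound the intersection number of two such surfaces
from below in terms of the Chern numbers of the normal bundles alone.
These are numerical forms, valid without ampleness, of the codimension two case of a conjecture of Hartshorne.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ and $C'$ be smooth curves with nef normal bundles on a smooth projective surface.
By the Hodge index theorem we have $C\cdot C'\geq\sqrt{C^2\,C'^2}$, so the normal bundles force the curves to meet in a
definite number of points, whatever the ambient surface is. In this note we study the problem of finding such an inequality
in codimension two. The qualitative form of the problem goes back to Hartshorne \cite[Ch.III, Conj.4.5]{Har70}.

\begin{conjecture}\label{conj}
Let $X$ and $Y$ be submanifolds with ample normal bundles of a projective manifold $Z$.
If $\dim X+\dim Y\geq\dim Z$, then $X\cap Y\neq\emptyset$.
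\end{conjecture}

If $X$ is a divisor, this is classical \cite{Har70}, so the first interesting case is that of two surfaces in a fourfold.
The conjecture was proven by L\"ubke for homogeneous $Z$ \cite{Lub80}. Further special ambient manifolds, among them
$\PP^2$-bundles over surfaces, are treated in \cite{Bar87, BPS90, Pet09}, in part under curvature assumptions.
Fulton and Lazarsfeld \cite{FL82} showed that it would suffice to move a multiple of $X$, and that this is not always possible.

A numerical statement meets two obstacles that do not exist for curves. The intersection form of a fourfold is positive
definite on primitive $(2,2)$-classes, and two nef classes can have a negative product \cite{DELV11}.
Moreover a smooth quadric fourfold contains two disjoint planes, both with globally generated normal bundle
and self-intersection one. Our main result says that nothing worse than the quadric can happen.

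\begin{theorem}\label{thmnef}
Let $Z$ be a smooth projective fourfold, and let $X_1,\dots,X_r\subset Z$ be smooth surfaces with nef normal bundles.
Then for all real numbers $a_i\geq0$ we have
\[
\Big(\sum a_iX_i\Big)^2\geq\frac12\Big(\sum a_i\sqrt{X_i^2}\Big)^2 .
\]
\end{theorem}

For nef curves on a surface the same inequality with constant $1$ is the Hodge index theorem.
The two planes in the quadric show that $\frac12$ cannot be improved.

\begin{corollary}\label{cortwo}
Among any three smooth surfaces in $Z$ with nef normal bundles and positive self-intersection, two meet.
If $X$ is such a surface, the image of $\pi_1(X)$ in any finite quotient of $\pi_1(Z)$ has index at most two.
\end{corollary}

Index two does occur (cf.\ Example \ref{exindex}). For finiteness of the index when the normal bundle is ample, see \cite{NR98}.

The normal bundle $N$ of a plane in the quadric satisfies $c_1(N)^2=c_2(N)$, while a nef bundle always satisfies
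$c_1(N)^2\geq c_2(N)$. For globally generated normal bundles this equality is the only obstruction to a lower bound
for two surfaces.

\begin{theorem}\label{thmspanned}
Let $X$ and $Y$ be smooth surfaces in a smooth projective fourfold. Suppose that the normal bundle $N$ of $X$
is globally generated with $c_2(N)>0$, and that the normal bundle of $Y$ is nef. Then
\[
X\cdot Y\geq\frac1{24}\Big(1-\frac{c_2(N)}{c_1(N)^2}\Big)\sqrt{X^2\,Y^2}.
\]
\end{theorem}

Here $X$ is not supposed to move, and $N$ may have a trivial quotient along a curve through every point of $X$.
We do not know whether the theorem holds when $N$ is only nef.
If $N$ is ample, a small twist in the proof of Theorem \ref{thmnef} gives an explicit positive bound
(cf.\ Proposition \ref{propnef}), and hence the qualitative statement.

\begin{corollary}\label{corample}
Conjecture \ref{conj} holds if $X$ and $Y$ have codimension two.
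\end{corollary}

Our method gives nothing in codimension three or more, where the Hodge--Riemann relations have the wrong sign.

The proofs compare the self-intersection with an auxiliary invariant $v(\gamma)$, the infimum of
$\gamma\cdot A^2/\sqrt{A^4}$ over the polarisations $A$ of all birational models of $Z$.
It is superadditive by definition. We show that $\gamma^2\geq v(\gamma)^2$ for every nef class $\gamma$: the Lefschetz
decomposition of $\gamma$ has one term of negative square, over which we have no control, and we eliminate it
by taking $A$ almost minimal. In the other direction, a computation on the normal bundle gives $v(X)^2\geq\frac12X^2$.

\section{Notation and basic remarks}

We work over $\C$, and manifolds and smooth surfaces are connected. Cycle classes have real coefficients.
A \emph{model} of a projective manifold $Z$ is a projective manifold with a birational morphism to $Z$.
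We denote a class and its pull-backs by the same letter, and compute products on a common model.
For divisor classes we write $D\leq D'$ if $D'-D$ is pseudo-effective.

A cycle class $\gamma$ of codimension two on a fourfold is \emph{nef} if $\gamma\cdot S\geq0$ for every surface $S$.
It then stays nef on every model. If $A$ is nef and $D\leq D'$, we have $\gamma AD\leq\gamma AD'$; in particular
\begin{equation}\label{mono}
\gamma A^2\leq\gamma A'^2\qquad\text{if $A\leq A'$ are nef.}
\end{equation}
By a theorem of Fulton and Lazarsfeld the class of a smooth surface $X$ with nef normal bundle $N$ is nef
\cite{FL82}, \cite[Ch.8.4]{Laz04}. Recall that $X^2=c_2(N)$.

If $M_1,\dots,M_{n-2}$ are nef classes on a projective $n$-fold, the form $Q(y,z)=yzM_1\cdots M_{n-2}$ on divisor classes
has at most one positive eigenvalue. We refer to this as the index theorem. It implies
$Q(u,u)Q(y,y)\leq Q(u,y)^2$ whenever $Q(u,u)>0$. It also implies $Q(y,y)\leq0$ whenever $y$ is orthogonal to a class
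$u\notin\ker Q$ with $Q(u,u)\geq0$.

We will use the following properties of the volume on a projective manifold of dimension $n$.

\begin{theorem}\label{thmvolume}\
\begin{enumerate}
\item (Siu \cite[Thm.2.2.15]{Laz04}) If $A$ and $B$ are nef, then $\vol(A-B)\geq A^n-nA^{n-1}B$.
In particular $B\leq n\frac{A^{n-1}B}{A^n}A$ if $A^n>0$.
\item (Fujita \cite[Thm.11.4.4]{Laz04}) If $D$ is big and $\eta>0$, there is an ample class $A\leq D$ on some model
with $A^n\geq\vol(D)-\eta$.
\item (Boucksom--Favre--Jonsson \cite[Thms.A, B]{BFJ09}) The volume is $C^1$ on the big cone. Its differential at $D$ is
$n\langle D^{n-1}\rangle$ for a curve class $\langle D^{n-1}\rangle$ such that
$\langle D^{n-1}\rangle\cdot G\leq\vol(D|_G)$ for every prime divisor $G$.
\item (Kaveh--Khovanskii \cite{KK12}) Let $\bigoplus R_m$ be a graded subalgebra of the section ring of a line bundle, with
$\dim R_m\sim w\,m^n/n!$ and $w>0$. Let $mA_m$ be the moving part of $R_m$, on a model where it is base-point free.
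Given $\eta>0$, we have $A_m^n\geq w-\eta$ for some $m$.
\end{enumerate}
\end{theorem}

Integrating the third statement we get, for any class $D$, any prime divisor $G$ and any $s\geq 0$,
\begin{equation}\label{slice}
\vol(D)-\vol(D-sG)\leq n\int_0^s\vol\big((D-tG)|_G\big)\,dt.
\end{equation}

\begin{definition}
Let $\gamma$ be a nef class of codimension two on a smooth projective fourfold $Z$. We set
\[
v(\gamma)=\inf\frac{\gamma\cdot A^2}{\sqrt{A^4}},
\]
where $A$ runs over the ample classes on all models of $Z$.
\end{definition}

By continuity we may as well let $A$ be nef and big. Clearly $v$ is homogeneous and $v(\gamma+\gamma')\geq v(\gamma)+v(\gamma')$.
Functionals of this type on a fixed manifold were introduced by Xiao and Lehmann--Xiao \cite{Xia17, LX16}, mainly for curve classes.
For nef classes on all models at once, cf.\ \cite{DF22}.

\section{Nef classes of codimension two}

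\begin{theorem}\label{thmsquare}
Let $\gamma$ be a nef class of codimension two on a smooth projective fourfold $Z$. Then $\gamma^2\geq v(\gamma)^2$.
\end{theorem}

\begin{remark}
For positive $(2,2)$-forms with constant coefficients, the non-negativity of the square is due to B{\l}ocki and Pli\'s \cite{BP13}.
\end{remark}

The infimum defining $v(\gamma)$ need not be attained on any model, so we need two estimates whose constants do not depend on the manifold.
The first one is an algebraic counterpart of the uniform bounds for functions with bounded Laplacian in K\"ahler geometry
\cite{GPSS24, GT25}, which also rest on a comparison with the Monge--Amp\`ere operator.

\begin{lemma}\label{lemmavolume}
Set $c_0=14e^4$. Let $A$ be an ample class on a smooth projective fourfold, and let $x$ be a divisor class such that
$A^3x=0$ and $|A^2xG|\leq A^3G$ for every prime divisor $G$. Then $\pm x\leq c_0A$ and
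\[
\vol(A+tx)\geq(1-c_0^2t^2)A^4\qquad\text{for all } t\in\R.
\]
\end{lemma}

\begin{proof}
We may suppose that $A^4=1$ and $x\neq0$. Let $\tau>0$ be the smallest number such that $\pm x\leq\tau A$.
For $0\leq t<1/\tau$ the class $D_t=A+tx$ is big; set $h(t)=1-\vol(D_t)$.
If $G$ is a prime divisor and $D_t|_G$ is big, Fujita approximation and the index theorem on $G$ give
\[
\vol(D_t|_G)\leq\frac{(D_tA^2G)^3}{(A^3G)^2}\leq(1+t)^3A^3G.
\]
By Theorem \ref{thmvolume}(3) the curve class $R_t=(1+t)^3A^3-\langle D_t^3\rangle$ is therefore non-negative on pseudo-effective divisors.
Since $A^3x=0$ and $\langle D_t^3\rangle D_t=\vol(D_t)$, we have
\[
h'(t)=4R_tx,\qquad R_tD_t=(1+t)^3-1+h(t).
\]
If $R_tx\geq0$, then $R_tx\leq\tau R_tA\leq\tau R_tD_t$. If $R_tx<0$, the inequality $R_tx\leq\tau R_tD_t$ is trivial.
Thus $h'\leq4\tau(7t+h)$ for $t\leq1$, and Gronwall's lemma yields
\[
h(t)\leq14\tau t^2e^{4\tau t}\leq c_0\tau t^2\qquad\text{for }0\leq t\leq\min(1,1/\tau).
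\]
The same holds for $-x$. One of the classes $A\pm x/\tau$ has volume zero, so if $\tau\geq1$ we get $1\leq c_0/\tau$.
Hence $\tau\leq c_0$ in all cases. The inequality follows for $|t|\leq1/c_0$, and it is empty for larger $|t|$.
\end{proof}

\begin{lemma}\label{lemmaclose}
Let $B$ be an ample class with $B^4=1$ on a smooth projective fourfold, let $F\neq0$ be nef, and set $A=B+F$.
Suppose that $A^4\leq2$. If $x$ is a divisor class with $A^3x=0$, then
\[
|B^3x|\leq48\,(A^4-1)\sqrt{-A^2x^2}.
\]
\end{lemma}

\begin{proof}
Set $\ell_i=A^{3-i}B^ix$ and $\varepsilon_i=A^{3-i}B^iF>0$ for $0\leq i\leq3$, so $\sum\varepsilon_i=A^4-1\leq1$.
For $i\leq2$ set $Q_i(y,z)=A^{2-i}B^iyz$, and define $u_i\geq0$ by $u_i^2=\max(\ell_i^2,-Q_i(x,x))$.
We have $Q_i(A,A)\geq1$, and by the index theorem the form
\[
\langle y,z\rangle_i=\frac{Q_i(y,A)Q_i(z,A)}{Q_i(A,A)}-Q_i(y,z)
\]
is positive semidefinite. Since $\langle x,x\rangle_i\leq2u_i^2$ and $\langle F,F\rangle_i\leq\varepsilon_i^2$, the Cauchy--Schwarz inequality gives
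\[
|\ell_i-\ell_{i+1}|=|Q_i(x,F)|\leq3\varepsilon_iu_i .
\]
For $i=0,1$ the index theorem for $A^{1-i}B^iF$ gives
\[
Q_i(x,x)-Q_{i+1}(x,x)\leq(\ell_i-\ell_{i+1})^2/\varepsilon_i\leq9u_i^2 .
\]
Thus $u_{i+1}\leq4u_i$. As $\ell_0=0$, we get $|\ell_3|\leq3\sum_{i\leq2}\varepsilon_iu_i\leq48(A^4-1)u_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsquare}]
Fix an ample class $H$ on $Z$. It is enough to treat $\gamma+\theta H^2$ for every $\theta>0$, so we may suppose that
$\gamma-\theta H^2$ is nef. The class $CH^2-\gamma$ is nef for large $C$, as one sees by representing $\gamma$ by a smooth form.
We will choose a small $\varepsilon>0$ and then $\eta>0$ small with respect to $\varepsilon$.
The letter $C$ denotes constants depending only on $(Z,H,\gamma)$, and $C_\varepsilon$ may also depend on $\varepsilon$.

{\it Step 1: choice of the polarisation.}
Let $m_\varepsilon$ be the infimum of $\gamma(B+\varepsilon H)^2$ over the nef classes $B$ on models of $Z$ with $B^4\geq1$.
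Choose an ample class $B$ on a model $Z'$ such that $B^4=1$ and
\[
\gamma A^2\leq m_\varepsilon+\eta,\qquad\text{where }A=B+\varepsilon H.
\]
Then $\theta B^2H^2\leq\gamma A^2\leq C$. By the Khovanskii--Teissier inequalities the numbers $B^3H$ and $BH^3$ are bounded
below by a positive constant and their product is at most $(B^2H^2)^2$. So $B^3H\leq C$. It follows that $H\leq CB$ and $A^4-1\leq C\varepsilon$.

{\it Step 2: first order conditions.}
Set $\rho=\gamma AB\in[0,C]$ and $\Gamma=\gamma A-\rho B^3$, so that $\Gamma B=0$. We claim that
\[
(*)\qquad \Gamma P\geq-C\sqrt\eta\ \text{ for every nef class $P\leq2A$ on a model},\qquad\Gamma A\leq C\sqrt\eta .
\]
All the nef classes below are $\leq CB$, so by (\ref{mono}) the error terms are uniform.
For $s>0$ the class $B_s=(1+4sB^3P)^{-1/4}(B+sP)$ is nef and $B_s^4\geq1$. Hence
\[
m_\varepsilon\leq\gamma(B_s+\varepsilon H)^2\leq\gamma A^2+2s\,\Gamma P+Cs^2,
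\]
and $s=\sqrt\eta$ gives the first inequality.

For the second one, set $u=(1-4sB^3H-s^2)^{-1/4}$. By Theorem \ref{thmvolume}(1),(2) there is a nef class
$B'\leq u(B-sH)$ with $B'^4\geq1$. For $s$ small with respect to $\varepsilon$ the class $uB+(\varepsilon-us)H$ is nef,
and it is $\geq B'+\varepsilon H$. So by (\ref{mono})
\[
m_\varepsilon\leq\gamma\big(uB+(\varepsilon-us)H\big)^2\leq\gamma A^2-2s\,\Gamma H+Cs^2.
\]
Taking $s=\sqrt\eta$ we get $\Gamma A=\varepsilon\,\Gamma H\leq C\sqrt\eta$.

{\it Step 3: the Lefschetz decomposition.}
Set $c=\gamma A^2/A^4\leq C$. By the hard Lefschetz theorem there is a divisor class $x$ on $Z'$ with $A^2x=\gamma A-cA^3$.
Then $A^3x=0$, and $\beta=\gamma-cA^2-Ax$ is a real primitive class of type $(2,2)$. The Hodge--Riemann relations give $\beta^2\geq0$.
Writing $\|x\|^2=-A^2x^2$, we obtain
\[
(**)\qquad\gamma^2=c^2A^4-\|x\|^2+\beta^2\geq v(\gamma)^2-\|x\|^2 .
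\]

{\it Step 4: the class $x$ is small.}
For every prime divisor $G$ on $Z'$ we have
\[
0\leq\gamma AG\leq CH^2AG\leq C\varepsilon^{-2}A^3G,
\]
so $|A^2xG|\leq C_\varepsilon A^3G$. Set $t=\eta^{1/4}$. By Lemma \ref{lemmavolume} and Fujita approximation there is a nef class
$P\leq A+tx\leq2A$ on some model with $P^4\geq A^4-C_\varepsilon t^2$. The class $R=A+tx-P$ is pseudo-effective, and
\[
B^3R\leq A^3R=A^4-A^3P\leq A^4-(A^4)^{3/4}(P^4)^{1/4}\leq C_\varepsilon t^2 .
\]
Since $\gamma AR\geq0$, it follows from $(*)$ that
\[
t\,\Gamma x=\Gamma P-\Gamma A+\Gamma R\geq-C\sqrt\eta-\rho B^3R\geq-C_\varepsilon t^2 .
\]
On the other hand $\Gamma x=-\|x\|^2-\rho B^3x$, and $|B^3x|\leq C\varepsilon\|x\|$ by Lemma \ref{lemmaclose}. Therefore
\[
\|x\|^2\leq C\varepsilon\|x\|+C_\varepsilon\eta^{1/4}.
\]
So $\|x\|$ can be made arbitrarily small, and we conclude by $(**)$.
\end{proof}

\section{Proof of Theorem \ref{thmnef}}

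In this section and the next, $X$ is a smooth surface in a smooth projective fourfold $Z$, with nef normal bundle $N$.
We set $L=c_1(N)$ and $q=c_2(N)$, and we suppose that $q>0$.
Let $\pi:\PP\to X$ be the bundle of lines in $N$. Denote by $\lambda$ the class of the tautological subbundle,
by $\xi=L-\lambda$ that of the quotient, and by $f$ the class of a fibre. Then $\xi$ is nef, and ample if $N$ is ample. We have
\begin{equation}\label{relations}
\lambda\xi=qf,\qquad\xi f=1,\qquad\lambda f=-1,\qquad\xi^2L=L^2,\qquad\xi^3=L^2-q .
\end{equation}

\begin{proposition}\label{propnef}
Let $\delta\geq0$ be such that $M=\xi-\delta L$ is nef and $\delta L^2\leq q$. Set $q_\delta=q-\delta^2L^2$, and suppose that
$\delta M^3<q_\delta$. Then
\[
v(X)^2\geq\frac{q_\delta}{2-\delta M^3/q_\delta}.
\]
In particular $v(X)^2\geq\frac12X^2$, and the inequality is strict if $N$ is ample.
\end{proposition}

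\begin{remark}
The last sentence follows from the first by taking $\delta=0$, respectively $\delta>0$ small: the twist costs a term of order $\delta^2$
and gains a term of order $\delta$. For a plane in the quadric fourfold we have $v(X)^2=\frac12X^2$.

It is a classical idea to bound spaces of sections on $Z$ by means of the normal bundle of a subvariety, cf.\ \cite{Har70, Ott16}.
What we need here is the exact constant, for polarisations of all models.
\end{remark}

\begin{lemma}\label{lemmacone}
Let $\bar N$ be the projective completion of the total space of $N$, and let $v_0$ be the invariant $v$ of the zero section $X\subset\bar N$.
Then $v(X)\geq v_0$.
\end{lemma}

\begin{proof}
Let $A$ be a very ample divisor on a model $\mu:Z'\to Z$. Set $D=\mu_*A$ and $R_m=H^0(Z',mA)\subset H^0(Z,mD)$.
A section of $mD$ of order $j$ along $X$ has an initial form in $H^0(X,S^jN^*\otimes\sO_X(mD))$, which we view as a section on the
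total space of $N$. Let $\bar R_m$ be the span of the initial forms of the elements of $R_m$. Then $\dim\bar R_m=\dim R_m$.
Since $j/m$ is bounded, the $\bar R_m$ form a graded subalgebra of the section ring of a line bundle on $\bar N$.
Given $\eta>0$, by Theorem \ref{thmvolume}(4) we can fix $m$ such that the moving part $mA_0$ of $\bar R_m$ satisfies $A_0^4\geq A^4-\eta$.
It suffices to show that $X\cdot A^2\geq X\cdot A_0^2$, since the right hand side is at least $v_0\sqrt{A^4-\eta}$.

Let $\mathcal Z\to\PP^1$ be the deformation to the normal cone \cite[Ch.5]{Ful98}. Its fibre over $t\neq0$ is $Z$, and its fibre over $0$ is the
union of $\bar N$ and the blow-up of $Z$ along $X$. The subvariety $\mathcal X=X\times\PP^1$ is disjoint from the second component and meets
$\bar N$ transversally along the zero section. Hence $\mathcal X\cdot S\geq0$ for every surface $S$ in the special fibre.

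Choose a basis $(f_i)$ of $R_m$ whose initial forms are a basis of $\bar R_m$, and let $j_i$ be the order of $f_i$ along $X$.
The section $t^{-j_i}f_i$ extends across $N\subset\mathcal Z$ and restricts there to the initial form of $f_i$.
Let $g$ and $h$ be two general linear combinations of these sections. For $t=0$ and for general $t$,
let $S_t$ be the closure of the part of $\{g=h=0\}$ lying outside the base locus, in $N$ and in $Z$ respectively.
By Bertini's theorem $g$ and $h$ meet transversally there, and $S_0$ and $S_t$ represent the direct images of $m^2A_0^2$ and $m^2A^2$.
Near a general point of any component of $S_0$ the locus $\{g=h=0\}\subset\mathcal Z$ is smooth over $\PP^1$ and avoids the base loci.
So the limit of the cycles $S_t$ is the sum of $S_0$ and an effective cycle. Intersecting with $\mathcal X$ we get $X\cdot S_t\geq X\cdot S_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propnef}]
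By Lemma \ref{lemmacone} we may suppose that $Z=\bar N$. The blow-up $W$ of $\bar N$ along $X$ is a $\PP^1$-bundle over $\PP$, so $L$, $\xi$ and $M$
define nef classes on $W$. The exceptional divisor $E\simeq\PP$ is a section with $E|_E=\lambda$, and the pull-back of the class of $X$ is $E\xi$
\cite[Prop.6.7]{Ful98}. We write $M^3$ for the number computed on $\PP$, and set $\theta=\delta M^3/q_\delta<1$.

{\it Step 1: the twisted class.}
Set $\gamma=EM$. By (\ref{relations}) we have $\gamma^2=\lambda M^2=q_\delta$ and
\[
\lambda M=(q-\delta L^2)f+\delta L\xi .
\]
This shows that $\gamma$ is non-negative on the surfaces contained in $E$. It is non-negative on the other surfaces because $M$ is nef. So $\gamma$ is nef.
Let $A$ be an ample class on a model $\mu:W'\to W$, and set
\[
x=\gamma A^2,\qquad p=\gamma AM,\qquad\sigma=\gamma AE .
\]
Since the pull-back of $E$ is effective, we have $X\cdot A^2=x+\delta ELA^2\geq x$. For the same reason the formula for $\lambda M$ and the relation
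$L\xi=\xi^2+qf$ give
\[
\sigma\geq\delta\,AEL\xi\geq\delta\,AE\xi^2\geq\delta p .
\]
Set $A_W=\mu_*A$. The class $A_W^2-\mu_*(A^2)$ is a limit of effective classes, as one sees by intersecting two general members when $A$ is very ample.
Hence $x\leq\gamma A_W^2$, while $p=\gamma A_WM$. The index theorem on $E$ now gives $xM^3\leq p^2$, and thus
\[
\sigma p\geq\theta q_\delta x.
\]

{\it Step 2: a bound for $A^3M$.}
Since $E^2M^2=q_\delta>0$, we have $b=A^2M^2>0$, and the index theorem for $M^2$ gives $bq_\delta\leq p^2$.
So $p>0$, and $t=b/p$ can be written $t=up/q_\delta$ with $0<u\leq1$.
The class $A-tE$ is orthogonal to $M$ for the form defined by $AM$. By the index theorem $(A-tE)^2AM\leq0$, that is $A^3M\leq2tx-t^2\sigma$. Therefore
\[
(*)\qquad q_\delta\,A^3M\leq(2u-\theta u^2)\,xp\leq(2-\theta)\,xp .
\]

{\it Step 3: integration.}
Fix $s>0$ and set $A_0=A$. As long as $A_i^4>4sA_i^3M+s^2$, Theorem \ref{thmvolume}(1),(2) provides an ample class $A_{i+1}\leq A_i-sM$ on some model such that
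\[
A_{i+1}^4\geq A_i^4-4sA_i^3M-s^2 .
\]
Since $A-isM$ is pseudo-effective, the process stops at an index $I\leq A^4/(sA^3M)$. Let $x_i$ and $p_i$ be the numbers attached to $A_i$.
Summing up and using $(*)$ we get, as $s\to0$,
\[
q_\delta A^4\leq q_\delta\sum_{i=0}^I(4sA_i^3M+s^2)\leq4(2-\theta)s\sum_{i=1}^Ix_ip_i+O(s).
\]
By (\ref{mono}) applied to $A_i+sM\leq A_{i-1}$ we have $2sp_i\leq x_{i-1}-x_i$, so $4sx_ip_i\leq x_{i-1}^2-x_i^2$.
Hence $q_\delta A^4\leq(2-\theta)x^2\leq(2-\theta)(X\cdot A^2)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmnef}]
By Proposition \ref{propnef} we have $v(X_i)^2\geq\frac12X_i^2$, the case $X_i^2=0$ being trivial. The class $\sum a_iX_i$ is nef, so by Theorem \ref{thmsquare}
\[
\Big(\sum a_iX_i\Big)^2\geq v\Big(\sum a_iX_i\Big)^2\geq\Big(\sum a_iv(X_i)\Big)^2\geq\frac12\Big(\sum a_i\sqrt{X_i^2}\Big)^2. \qedhere
\]
\end{proof}

For two surfaces $X$ and $Y$ with nef normal bundles and positive self-intersection, the same argument applied to $X/\sqrt{X^2}+Y/\sqrt{Y^2}$ gives
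\begin{equation}\label{pair}
2+\frac{2\,X\cdot Y}{\sqrt{X^2\,Y^2}}\geq\Big(\frac{v(X)}{\sqrt{X^2}}+\frac1{\sqrt2}\Big)^2 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cortwo}]
If $r$ such surfaces are pairwise disjoint, Theorem \ref{thmnef} with $a_i=1/\sqrt{X_i^2}$ reads $r\geq r^2/2$. So $r\leq2$.
Let $Z'\to Z$ be the Galois covering given by a finite quotient of $\pi_1(Z)$. The connected components of the preimage of $X$ have nef normal bundles
and positive self-intersection, and their number is the index in question.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corample}]
Cutting by general hyperplanes we may suppose that $\dim Z=4$. The second Chern class of an ample bundle is positive \cite[Ch.8.2]{Laz04},
and $v(X)^2>\frac12X^2$ by Proposition \ref{propnef}. So (\ref{pair}) gives $X\cdot Y>0$.
\end{proof}

\begin{example}\label{exindex}
Let $Q=\{\sum_{i=0}^2x_iy_i=0\}\subset\PP^5$. The involution $x\leftrightarrow y$ exchanges the disjoint planes $\Pi=\{x=0\}$ and $\{y=0\}$.
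Let it act on an elliptic curve $T$ as a translation of order two. The quotient of $Q\times T$ is a smooth fivefold containing $\Pi\times T$.
A general very ample divisor $Z$ in this fivefold meets $\Pi\times T$ in a smooth surface $X$ with globally generated normal bundle and $X^2>0$.
The induced \'etale double covering of $Z$ is connected, and it is trivial over $X$.
\end{example}

\section{The globally generated case}

\begin{proposition}\label{propspanned}
Suppose that $N$ is globally generated. Let $\tau\in[0,1]$ be such that $\xi-\tau L$ is the class of an effective $\R$-divisor on $\PP$. Then
\[
v(X)^2\geq\frac{X^2}{2-\tau/2}.
\]
\end{proposition}

\begin{proof}
{\it Step 1: reduction to an inequality on $X$.}
By Lemma \ref{lemmacone} it suffices to consider an ample class $A$ on a model $\mu:W\to\bar N$. Since $N$ is globally generated,
the preimage of a general section of $N$ is a smooth surface that meets the exceptional locus of $\mu$ in dimension at most one.
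It is therefore a model of $X$, its class is the pull-back of the class of $X$, and its normal bundle is the pull-back of $N$.
Replacing $X$ by this surface does not affect $q$ or the assumptions, so we may suppose that $X\subset W$.

For a divisor class $a$ on $X$ set
\[
V(a)=4\int_0^\infty\vol_{\PP}(a-t\lambda)\,dt .
\]
Since $(a-t\lambda)\xi^2=aL-tq$, the integrand vanishes for $t\geq aL/q$, and $V$ is continuous.
Applying (\ref{slice}) to the exceptional divisor of the blow-up of $W$ along $X$ we get $A^4\leq V(A|_X)$. So it is enough to show that for every
$\kappa>2-\tau/2$ the function
\[
\Phi(a)=qV(a)-\kappa\vol(a)^2
\]
is non-positive.

Suppose that $\Phi(a_0)>0$. The direct image $S^jN^*$ of $-j\lambda$ is a subbundle of a trivial bundle. It follows that $V$ vanishes outside the big cone,
and that it does not change when a big class is replaced by the positive part of its Zariski decomposition.
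Thus the maximum of $\Phi$ on the compact set $\{0\leq a\leq a_0\}$ is attained at a nef and big class $a$.

{\it Step 2: choice of a direction.}
Write $\xi-\tau L=\sum c_iD_i$ with prime divisors $D_i$ and $c_i>0$. By (\ref{relations}) we have $\sum c_iD_if=1$ and $\sum c_i\,a\lambda D_i=\tau\,aL$.
If $D_if=0$, then $D_i$ is the preimage of a curve and $a\lambda D_i\leq0$. So there is a prime divisor $D$ with
\[
j=Df>0\qquad\text{and}\qquad a\lambda D\geq j\tau\,aL .
\]
Write $D=j(B-\lambda)$ with $B$ a class on $X$. Then $jB=\pi_*(\xi D)$ is nef. Moreover $jLB=(\lambda+\xi)\xi D\geq jq$.
By Theorem \ref{thmvolume}(1) we have $2(aL)(aB)\geq(a^2)(LB)\geq q\,a^2$.
Set $g=a^2$ and $p=aB>0$, and divide all intersection numbers and volumes on $D$ by $j$. Then on $D$ we have
\[
a^2=g,\qquad a\xi=p,\qquad\lambda\xi=q,\qquad a\lambda\geq\frac{\tau gq}{2p}.
\]

{\it Step 3: volumes on $D$.}
Let $t=yp/q$ with $y\geq0$. Suppose that $a-t\lambda$ is big on $D$, and let $P$ be its positive part on a resolution of $D$.
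Then $u=P\xi/p$ satisfies $0\leq u\leq1-y$, and $Pa\leq g(1-\tau y/2)$. Since $(P-ua)\xi=0$, the index theorem gives
\[
P^2\leq2u\,Pa-u^2g\leq g\big(u(2-\tau y)-u^2\big)\leq g(1-y)(1+y-\tau y),
\]
where we used that the third expression increases with $u$ for $u\leq1-y$. Integrating over $0\leq y\leq1$ we obtain
\[
\int_0^\infty\vol_D(a-t\lambda)\,dt\leq\frac{gp}{3q}\Big(2-\frac\tau2\Big).
\]

{\it Step 4: conclusion.}
We have $a-t\lambda-sD/j=(a-sB)-(t-s)\lambda$, and this class is not big for $t<s$.
Apply (\ref{slice}) to $a-t\lambda$ and the divisor $D$, and integrate over $0\leq t\leq aL/q$. By Step 3 we get, as $s\to0^+$,
\[
q\big(V(a)-V(a-sB)\big)\leq4\Big(2-\frac\tau2\Big)gp\,s+o(s).
\]
On the other hand $\vol(a)^2-\vol(a-sB)^2=4gp\,s+o(s)$. Hence $\Phi(a-sB)>\Phi(a)$ for small $s>0$.
Since $0\leq a-sB\leq a_0$, this contradicts the choice of $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmspanned}]
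Set $\sigma=1-q/L^2\in[0,1)$. As $X\cdot Y\geq0$, we may suppose that $\sigma>0$ and $Y^2>0$.
By (\ref{relations}) and Theorem \ref{thmvolume}(1) the class $\xi-\tau L$ is big for $0\leq\tau<\sigma/3$. Proposition \ref{propspanned} therefore gives
\[
\frac{v(X)}{\sqrt{X^2}}\geq\frac1{\sqrt{2-\sigma/6}}\geq\frac1{\sqrt2}\Big(1+\frac\sigma{24}\Big).
\]
So the right hand side of (\ref{pair}) is at least $2+\sigma/12$, which is the claim.
\end{proof}

\end{document}
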